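\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Direct images at singular fibers]{On the global generation of pluricanonical direct images at singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

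\begin{abstract}
We prove a form of the relative Fujita conjecture of Popa and Schnell that holds at every point of the base. Let $f\colon X\to Y$ be a surjective morphism of smooth projective varieties, let $n=\dim Y$, and let $L$ be ample on $Y$. Then $f_*(K_X^{\otimes a})\otimes K_Y\otimes L^{\otimes b}$ is globally generated for $b\ge a(n+1)+(n+1)^{4+\log n}$. The same holds for Kawamata log terminal pairs. The coefficient $n+1$ of $a$ is optimal. Without the factor $K_Y$, no bound depending only on $a$ and $n$ exists.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. This paper concerns the following relative form of Fujita's freeness conjecture.

\begin{conj}[{\cite[Conjecture 1.3]{PS14}}]\label{conj}
Suppose that $f\colon X\to Y$ is a morphism between smooth projective varieties, $n=\dim Y$, and $L$ is an ample line bundle on $Y$. Then $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is globally generated whenever $a\ge1$ and $b\ge a(n+1)$.
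\end{conj}

Popa and Schnell settled the case where $L$ has no base points. For an arbitrary ample $L$, Dutta \cite{Dut}, Deng \cite{Deng} and Dutta--Murayama \cite{DM} found bounds at general points of $Y$. Iwai showed that every regular value is such a point.

\begin{thm}[{\cite[Theorem 1.4]{Iwai}}]
If $f$ is surjective and $b\ge a(n+1)+\frac{n(n-1)}{2}$, then global sections generate $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ at each regular value of $f$.
\end{thm}

Less is known at critical values. Kawamata \cite{Kaw02} treated $a=1$ when the discriminant has normal crossings. Ejiri \cite{Eji} gave bounds that depend on a globally generated power of $L$. The case $f=\mathrm{id}$ is Fujita's conjecture; Han \cite{Han} obtained a linear bound for it, and the preprint \cite{OAI} proves the sharp bound. One can also apply the theorem of Popa and Schnell to an ample and globally generated bundle $K_Y\otimes L^{\otimes m}$. This works at every point, but it adds $a(n+1)$ copies of $K_Y$ to the twist.

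We show that one copy is enough, for every $a$ and $n$ and for arbitrary singular fibers. Put
$$
h_n=1+\frac12+\dots+\frac1n,\qquad C_n=(n+1)^{\lceil h_n\rceil+2}\le (n+1)^{4+\log n}.
$$
We begin with smooth $X$.

\begin{thm}\label{main}
Suppose that $f\colon X\to Y$ is a surjective morphism between smooth projective varieties, $n=\dim Y\ge1$, and $L$ is an ample line bundle on $Y$. For all $a\ge1$ and $b\ge a(n+1)+C_n$, the sheaf
$$
f_*(K_X^{\otimes a})\otimes K_Y\otimes L^{\otimes b}
$$
is globally generated. So is $R^qf_*K_X\otimes K_Y\otimes L^{\otimes b}$ for all $q\ge0$ and $b>C_n$.
\end{thm}

This is a relative counterpart of the theorems of Demailly \cite{Dem} and Siu \cite{Siu} on $2K_Y+mL$. The log version below also shows that any positive fraction of $K_Y$ suffices.

\begin{thm}\label{main2}
Let $Y$, $n$ and $L$ be as in Theorem \ref{main}. Suppose that $(X,\Delta)$ is a projective Kawamata log terminal $\Q$-pair, $f\colon X\to Y$ is surjective, and $a(K_X+\Delta)$ is Cartier, where $a\ge1$. Put $\FF_a=f_*\OO_X(a(K_X+\Delta))$.
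\begin{enumerate}
\item $H^i(Y,\FF_a\otimes L^{\otimes b})=0$ for $i>0$ and $b\ge a(n+1)-n$.
\item $\FF_a\otimes K_Y\otimes L^{\otimes b}$ is globally generated for $b\ge a(n+1)+C_n$.
\item More generally, let $\kappa\ge1$ be an integer and let $M$ be a line bundle such that
$$
M-\frac{h_n}{\kappa}\bigl(K_Y+(n+1)^{\kappa+2}L\bigr)-(a-1)(n+1)L
$$
is ample. Then $\FF_a\otimes M$ is globally generated.
\end{enumerate}
\end{thm}

Popa and Schnell proved (1) for globally generated $L$. For ample $L$ and smooth $X$ with $\Delta=0$, they deduced it from a klt form of Conjecture \ref{conj}.

The identity of $\PP^n$ shows that the coefficient $n+1$ of $a$ cannot be lowered. The factor $K_Y$ is also necessary, so Conjecture \ref{conj} does need to be modified.

\begin{prop}\label{example}
Given $n\ge2$ and $a,b\ge1$, there are $f\colon X\to Y$ and $L$ as in Theorem \ref{main} such that $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$ is not globally generated.
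\end{prop}

\begin{rem}
We do not determine the best additive constant. In particular, we do not know whether $C_n$ can be replaced by a polynomial in $n$. The proofs do not use \cite{Han} or \cite{OAI}.
\end{rem}

Section 2 collects facts on direct images and log canonical centers. Section 3 proves Theorem \ref{main}, apart from a reduction step. That step is carried out for pairs in Section 4, where Theorem \ref{main2} is proved. Section 5 contains the proof of Proposition \ref{example}.

\section{Preliminary}

From now on $Y$ is a smooth projective variety of dimension $n\ge1$, and $L$ is an ample line bundle on $Y$. We often write line bundles additively. The log discrepancy over $Y$ of a divisorial valuation $v$ is denoted by $A(v)$.

\begin{dfn}
Let $H$ be a $\Q$-divisor on $Y$. A \emph{Koll\'ar sheaf of class $H$} is a sheaf $G=R^qh_*\LL$, where $h\colon T\to Y$ is a surjective morphism from a smooth projective variety and $\LL$ is a line bundle with
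$$
\LL\sim_\Q K_T+B+h^*H .
$$
Here $B$ is an effective $\Q$-divisor with simple normal crossing support and $\lfloor B\rfloor=0$. We regard these data as part of $G$.
\end{dfn}

If $M$ is a line bundle, then $G\otimes M$ is a Koll\'ar sheaf of class $H+M$.

\begin{thm}[{\cite[Theorem 10.19]{Kol95}}]\label{kollar}
A Koll\'ar sheaf is torsion free. If its class is nef and big, then its higher cohomology vanishes.
\end{thm}

\begin{dfn}
Let $G$ be as above. For an effective $\Q$-divisor $D$ on $Y$, a nonzero ideal $\fa\subset\OO_Y$ and a rational number $t\ge0$, put
$$
G(D,\fa^t)=R^qh_*\bigl(\LL\otimes\mathcal J(B+h^*D;(\fa\OO_T)^t)\bigr),
$$
where $\mathcal J$ denotes the multiplier ideal. We write $G(D)$ when $t=0$.
\end{dfn}

These sheaves can be computed on a birational model. Let $\sigma\colon Y'\to Y$ be birational, with $Y'$ smooth and projective and $\fa\OO_{Y'}=\OO_{Y'}(-F_\fa)$. For an effective $\Q$-divisor $\Gamma$ on $Y'$, take a sufficiently high log resolution $\nu\colon T'\to T$ with an induced morphism $h'\colon T'\to Y'$. Set
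$$
\LL_\Gamma=\nu^*\LL+K_{T'/T}-\lfloor\nu^*B+h'^*\Gamma\rfloor,
\qquad G'(\Gamma)=R^qh'_*\LL_\Gamma .
$$
Then $G'(\Gamma)$ is a Koll\'ar sheaf on $Y'$ of class $\sigma^*H-\Gamma$.

\begin{lem}\label{basic}
Let $G$ be a Koll\'ar sheaf of class $H$, and let $y\in Y$.
\begin{enumerate}
\item If $\Gamma=\sigma^*D+tF_\fa$, then $R^i\sigma_*G'(\Gamma)=0$ for $i>0$, and $\sigma_*G'(\Gamma)=G(D,\fa^t)$.
\item Each $G(D,\fa^t)$ is a subsheaf of $G$. Suppose that
$$
v(D)+t\,v(\fa)\ge v(D')+t'v(\fa')
$$
for every divisorial valuation $v$ whose center contains $y$. Then $G(D,\fa^t)\subset G(D',\fa'^{t'})$ near $y$.
\item If $D'$ is an effective integral divisor through $y$, then $G(D+D')\subset\m_yG$.
\item Let $\sigma$ be the blow-up of $y$, with exceptional divisor $E$. If $\sigma^*(H-D)-\rho E$ is nef and big, then $H^0(Y,G(D))$ maps onto the skyscraper sheaf $G(D)/G(D,\m_y^\rho)$.
\end{enumerate}
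\end{lem}

\begin{proof}
For every sufficiently ample $M$, the divisor $\sigma^*(M+H)-\Gamma$ is nef and big. Theorem \ref{kollar} and \cite[Lemma 4.3.10]{Laz} therefore give $R^i\sigma_*R^jh'_*\LL_\Gamma=0$ for all $i>0$ and all $j$. Local vanishing for multiplier ideals and the Leray spectral sequence now give (1).

The natural maps in (2) are generic isomorphisms of torsion free sheaves, so they are injective. Part (3) follows from the projection formula. In (4), part (1) and Theorem \ref{kollar} give $H^1(Y,G(D,\m_y^\rho))=0$.
\end{proof}

We also use two standard facts about effective $\Q$-divisors on a smooth variety.

\begin{thm}\label{lcfacts}
\leavevmode
\begin{enumerate}
\item \cite[Corollary 9.5.39]{Laz} In an algebraic family of divisors $D$ and points $w$, the condition $\lct_w(D)\le\theta$ is Zariski closed.
\item \cite[Proposition 1.5]{Kaw97} On the open set where $(Y,D)$ is log canonical, every component of the intersection of two lc centers is an lc center.
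\end{enumerate}
\end{thm}

\section{Proof of Theorem \ref{main}}

The main work is the following statement.

\begin{thm}\label{core}
Let $\kappa\ge1$ be an integer and put $P=K_Y+(n+1)^{\kappa+2}L$. If $G$ is a Koll\'ar sheaf of class $H$ and $H-\frac{h_n}{\kappa}P$ is ample, then $G$ is globally generated.
\end{thm}

Here is the plan. Fix $y\in Y$. We first show that a subvariety of dimension $d$ imposes more conditions on $|P|$ than vanishing to order $\kappa d$ at $y$ does. This gives divisors $D_1,\dots,D_n\in|P|$ that meet properly and satisfy $\mult_yD_d\ge\kappa d$.

Next we take a nonzero functional $\lambda$ on the fiber of $G$ at $y$. We add as much of $D_n$, then of $D_{n-1}$, and so on, as we can while keeping $\lambda$ nonzero on the resulting subsheaf of $G$. A summation formula shows that the total amount added is at most about $h_n/\kappa$. Vanishing then produces a global section on which $\lambda$ is nonzero.

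\subsection{Set up}
The following reduction is proved in Section 4.

\begin{prop}\label{reduction}
In the situation of Theorem \ref{main2}, assume that $\FF_a\ne0$. For every rational $t>n+1$, the sheaf $\FF_a$ is a Koll\'ar sheaf of class $-(a-1)tL$.
\end{prop}

Theorem \ref{main} follows from these two statements. Take $\kappa=\lceil h_n\rceil$, so that $P=K_Y+C_nL$. By the cone theorem $P$ is nef. Since $h_n/\kappa\le1$, it is enough that $H-P$ be ample.

For the first sheaf in Theorem \ref{main}, we have
$$
H-P=(b-C_n-(a-1)t)L,
$$
which is ample for $t$ close to $n+1$. For the second, $R^qf_*K_X$ is a Koll\'ar sheaf of class $0$, so $H-P=(b-C_n)L$.

The rest of this section proves Theorem \ref{core}.

\subsection{Adjoint divisors of high multiplicity}
We start with the limiting argument of Angehrn and Siu \cite{AS} (see also \cite[Section 6]{Kol97}), applied to several points at once.

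\begin{lem}\label{cut}
Let $D$ be an effective $\Q$-divisor on $Y$. Let $W$ be either $Y$ or an lc center of $(Y,D)$, and assume that $j=\dim W\ge1$. Let $y_1,\dots,y_N\in W$, and let $t>jN^{1/j}$ be rational. Then there is an effective $D'\sim_\Q tL$ such that $W\not\subset\Supp D'$ and $(Y,D+D')$ is not log canonical at any $y_i$.
\end{lem}

\begin{proof}
Since $L^j\cdot W\ge1$, for a large and divisible $k$ there is a subspace $V\subset H^0(Y,ktL)$ which restricts injectively to $W$ and satisfies
$$
\dim V>N\binom{kj+j}{j}.
$$
Given any $N$ smooth points of $W$, there is then a nonzero $s\in V$ such that $s|_W$ vanishes to order at least $kj+1$ at all of them.

We claim that there is a number $\theta<1$ with the following property: if $w\in W$ is general and $0\ne s\in V$ satisfies $\ord_w(s|_W)\ge kj+1$, then
$$
\lct_w\bigl(D+\tfrac1k\operatorname{div}s\bigr)\le\theta .
$$
For $W=Y$, blowing up $w$ gives $\theta=kn/(kn+1)$.

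Otherwise, let $F$ be a prime divisor on a smooth model of $Y$, with center $W$ and with $\alpha:=A(\ord_F)=\ord_FD$. Choose functions $z_1,\dots,z_j$ on $Y$ that restrict to local coordinates of $W$ at $w$. At a general point of $F$ over $w$, the map $F\to W$ is smooth. So the $z_i$ and a local equation $u$ of $F$ form part of a coordinate system there.

Let $v$ be the monomial valuation with $v(u)=kj+1$ and $v(z_i)=1$. Its center on $Y$ is $w$, and
$$
A(v)=(kj+1)\alpha+j,\qquad v(D)\ge(kj+1)\alpha .
$$
Since $s\in I_W+(z_1,\dots,z_j)^{kj+1}$, we also have $v(s)\ge kj+1$. The claim follows with $\theta=A(v)/(A(v)+1/k)$.

By Theorem \ref{lcfacts}(1), the set
$$
\bigl\{([s],w_1,\dots,w_N)\ :\ \lct_{w_i}\bigl(D+\tfrac1k\operatorname{div}s\bigr)\le\theta\text{ for all }i\bigr\}
$$
is closed in $|V|\times W^N$. It dominates $W^N$, so it maps onto $W^N$. Choose $s$ lying over $(y_1,\dots,y_N)$, and put $D'=\frac1k\operatorname{div}s$.
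\end{proof}

\begin{prop}\label{conditions}
Let $r\ge1$ and $m\ge(r+1)\binom{n+1}{2}+1$ be integers. If $Z\subset Y$ is an irreducible subvariety of dimension $d\ge1$, then the restriction map
$$
H^0(Y,K_Y+mL)\to H^0(Z,(K_Y+mL)|_Z)
$$
has rank greater than $r^d$.
\end{prop}

\begin{proof}
Put $N=r^d$ and take any points $y_1,\dots,y_N\in Z$. It suffices to find a section that vanishes at every $y_i$ but not identically on $Z$.

\emph{Step 1.} Start with $D=0$. Suppose that $(Y,D)$ is log canonical at the generic point of $Z$. Let $W$ be the minimal lc center containing $Z$, or put $W=Y$ if there is none. Put $j=\dim W$. Since $j\ge d$, we have $N^{1/j}\le r$, so Lemma \ref{cut} gives a divisor $D'\sim_\Q(jr+\frac1{4n})L$.

Let $c\le1$ be maximal such that $(Y,D+cD')$ is log canonical at the generic point of $Z$. Replace $D$ by $D+cD'$, and stop if $c=1$.

If $c<1$, the new pair has an lc center that contains $Z$ and lies in $\Supp D'$. If $W\ne Y$, then $W$ is still an lc center. By Theorem \ref{lcfacts}(2), the minimal lc center containing $Z$ is now strictly smaller than $W$, and we repeat the construction. When $W=Z$ we have $c=1$, so the process stops.

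The final pair is log canonical at the generic point of $Z$, and it is not log canonical at any $y_i$. Multiplying $D$ by a number slightly less than $1$, we obtain
$$
B_0\sim_\Q s_0L,\qquad s_0\le r\binom{n+1}{2}+\frac14,
$$
such that $(Y,B_0)$ is klt at some point $z\in Z$ and is not klt at any $y_i$.

\emph{Step 2.} Run the same process starting from $B_0$, with $Z$ replaced by $\{z\}$, with $r=1$, and with the single point $z$ in place of the $y_i$. This time $c<1$ at every stage, and we continue until $W=\{z\}$. We obtain an effective
$$
B_1\sim_\Q s_1L,\qquad s_1\le\binom{n+1}{2}+\frac14,
$$
such that $(Y,B_0+B_1)$ is log canonical at $z$ and has $z$ as an lc center.

Fix a rational $\rho>0$ such that $\frac12\sigma^*L-\rho E$ is ample on the blow-up of $z$. For small $\epsilon>0$, the divisor $D=B_0+(1-\epsilon)B_1$ is klt at $z$ and satisfies $\mathcal J(D;\m_z^\rho)\subset\m_z$. Since $m-s_0-s_1\ge\frac12$, Lemma \ref{basic}(4) applies to the Koll\'ar sheaf $K_Y+mL$. It gives a section of $(K_Y+mL)\otimes\mathcal J(D)$ that does not vanish at $z$. This section vanishes at every $y_i$, because $D\ge B_0$.
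\end{proof}

\begin{lem}\label{divisors}
Let $P$ be as in Theorem \ref{core}, and let $y\in Y$. There are divisors $D_1,\dots,D_n\in|P|$ such that, for $1\le d\le n$,
$$
\mult_yD_d\ge\kappa d,\qquad \dim(D_d\cap\dots\cap D_n)\le d-1 .
$$
\end{lem}

\begin{proof}
Put $r=(n+1)^\kappa$. Since $(r+1)\binom{n+1}2+1\le(n+1)^{\kappa+2}$, Proposition \ref{conditions} applies to $P$. The sections of $P$ that vanish to order at least $\kappa d$ at $y$ form a subspace of codimension at most
$$
\binom{n+\kappa d-1}{n}\le(n+1)^{\kappa d}=r^d .
$$
So they do not all vanish on any given subvariety of dimension $d$. Choose $D_n,D_{n-1},\dots,D_1$ in this order, each general among the divisors with the required multiplicity.
\end{proof}

\subsection{Local estimate}
The next lemma is a version for Koll\'ar sheaves of Musta\c t\u a's summation formula \cite{Mus}. The use of a \v Cech complex is in the spirit of \cite{JM}.

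\begin{lem}\label{sum}
Let $B_1,\dots,B_n$ be effective $\Q$-divisors on $Y$. Choose $k\ge1$ such that every $kB_i$ is integral, and put $\fa=\sum_i\OO_Y(-kB_i)$. Let $t_1,\dots,t_n\ge0$ be rational numbers with sum $t$. Then for every effective $\Q$-divisor $D$,
$$
G(D,\fa^{t/k})\subset\sum_{i=1}^nG(D+t_iB_i).
$$
\end{lem}

\begin{proof}
Take $\sigma\colon Y'\to Y$ as in Section 2, and put $F=F_\fa/k$. The divisors $B_i'=\sigma^*B_i-F$ are effective and have no common point. For $I\subset\{1,\dots,n\}$, put
$$
\Gamma_I=\sigma^*D+tF+\sum_{i\in I}t_iB_i'
=\sigma^*\Bigl(D+\sum_{i\in I}t_iB_i\Bigr)+\Bigl(\sum_{i\notin I}t_i\Bigr)F .
$$
The natural inclusions among the sheaves $G_I=G'(\Gamma_I)$, with the usual signs, form a complex
$$
0\to G_{\{1,\dots,n\}}\to\dots\to\bigoplus_{|I|=2}G_I\to\bigoplus_{|I|=1}G_I\to G_\emptyset\to0 .
$$
Outside $\Supp B_i'$ we have $G_{I\cup\{i\}}=G_I$ for every $I$, so the complex is exact there. These open sets cover $Y'$. Hence the complex is exact.

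By Lemma \ref{basic}(1), all its terms are $\sigma$-acyclic, so it remains exact after applying $\sigma_*$. Finally, $\sigma_*G_\emptyset=G(D,\fa^{t/k})$ and $\sigma_*G_{\{i\}}\subset G(D+t_iB_i)$.
\end{proof}

Fix $y\in Y$ and divisors $D_1,\dots,D_n$ as in Lemma \ref{divisors}, and write $\m=\m_y$. The following estimate takes the place of the fact that the local discrepancy of a pair is at most the dimension of its minimal lc center (compare \cite{Hel}).

\begin{lem}\label{deficit}
There is a rational $\delta>0$ such that, for every $0\le d\le n$, every rational $\eta>0$ and every effective $\Q$-divisor $D$, we have near $y$
$$
G\bigl(D,\m^{d+n\eta/\delta}\bigr)\subset\m G+\sum_{i>d}G(D+\eta D_i).
$$
\end{lem}

\begin{proof}
Decreasing $\delta$ preserves the inclusion, so we may fix $d$. Put $Z=\bigcap_{i>d}D_i$, with $Z=Y$ if $d=n$. Then $\dim Z\le d$. Let $A_1,\dots,A_d$ be general very ample divisors through $y$, so that $Z\cap A_1\cap\dots\cap A_d$ is finite.

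Let $Y_1\to Y$ be the blow-up of $y$, with exceptional divisor $E$. The strict transforms of the $A_j$ cut out a general linear subspace $\Lambda\subset E$ of codimension $d$. It is disjoint from the strict transform of $Z$. Near $\Lambda$, the ideal generated by the pullbacks of the equations of $D_{d+1},\dots,D_n$ therefore vanishes only on $E$. So it contains $\OO_{Y_1}(-N_0E)$ there, for some $N_0\ge1$. Put $\delta=1/N_0$.

Let $v$ be a divisorial valuation centered at $y$. If its center on $Y_1$ lies in $\Lambda$, then $\delta v(D_i)\le v(\m)$ for some $i>d$. If not, then $v(A_j)=v(\m)$ for some $j$.

Apply Lemma \ref{sum} with
$$
(B_i,t_i)=(A_i,1)\ \text{ for }i\le d,\qquad (B_i,t_i)=(\delta D_i,\eta/\delta)\ \text{ for }i>d .
$$
The ideal $\fa$ has finite zero set. We have just shown that $v(\fa)/k\le v(\m)$ for every $v$ centered at $y$. Since $t\le d+n\eta/\delta$, Lemma \ref{basic}(2) gives, near $y$,
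$$
G(D,\m^{d+n\eta/\delta})\subset G(D,\fa^{t/k})\subset\sum_{j\le d}G(D+A_j)+\sum_{i>d}G(D+\eta D_i).
$$
The first sum lies in $\m G$ by Lemma \ref{basic}(3).
\end{proof}

\subsection{Global extension}
We now prove Theorem \ref{core}. Let $\lambda\colon G\to\OO_Y/\m$ be a nonzero homomorphism. By Nakayama's lemma, it suffices to find a global section $s$ of $G$ with $\lambda(s)\ne0$.

Let $\eta>0$ be a small rational number, and put $\rho=n\eta/\delta$. We choose $c_n,c_{n-1},\dots,c_1\in\eta\mathbb Z_{\ge0}$ in this order, writing
$$
\Theta_d=\sum_{i>d}c_iD_i,\qquad\Theta_n=0 .
$$
Let $c_d$ be the largest multiple of $\eta$ such that $\lambda$ is nonzero on $G(\Theta_d+c_dD_d)$. It exists by Lemma \ref{basic}(3).

By maximality, $\lambda$ vanishes on $G(\Theta_{i-1}+\eta D_i)$ for every $i$. If $i>d$, then $\Theta_d\ge\Theta_{i-1}$, so $\lambda$ also vanishes on $G(\Theta_d+\eta D_i)$. Lemma \ref{deficit} now gives
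\begin{equation}\label{killed}
\lambda\bigl(G(\Theta_d,\m^{d+\rho})\bigr)=0\qquad(0\le d\le n).
\end{equation}
On the other hand, $\lambda(G(\Theta_0))\ne0$ by construction.

Put $u_d=\kappa\sum_{i\le d}ic_i$. The divisor $\Theta_0-\Theta_d$ has multiplicity at least $u_d$ at $y$, so $G(\Theta_0)\subset G(\Theta_d,\m^{u_d})$. Comparing this with \eqref{killed}, we find that $u_d<d+\rho$ for every $d$. Summation by parts gives
\begin{equation}\label{cost}
\kappa\sum_{d=1}^nc_d=\sum_{d=1}^n\frac{u_d-u_{d-1}}{d}
=\frac{u_n}{n}+\sum_{d=1}^{n-1}\frac{u_d}{d(d+1)}<h_n+\rho .
\end{equation}

Let $\sigma$ be the blow-up of $y$. Since $P$ is nef, \eqref{cost} shows that $\sigma^*(H-\Theta_0)-\rho E$ is the sum of a nef class and
$$
\sigma^*\Bigl(H-\frac{h_n+\rho}{\kappa}P\Bigr)-\rho E .
$$
The latter class is ample for small $\eta$, because $\delta$ does not depend on $\eta$. By Lemma \ref{basic}(4), $H^0(Y,G(\Theta_0))$ maps onto $G(\Theta_0)/G(\Theta_0,\m^\rho)$. By \eqref{killed} with $d=0$, the map $\lambda$ induces a nonzero functional on this quotient. Hence $\lambda(s)\ne0$ for some global section $s$ of $G(\Theta_0)\subset G$. This proves Theorem \ref{core}.\qed

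\section{On a log case}

We prove Proposition \ref{reduction} and then Theorem \ref{main2}. We need the following three results.

\begin{thm}\label{tools}
\leavevmode
\begin{enumerate}
\item \cite[Variant 1.6]{PS14} In the situation of Theorem \ref{main2}, let $A$ be ample and globally generated on $Y$. Then $\FF_j\otimes A^{\otimes j(n+1)}$ is globally generated whenever $j\ge1$ and $j(K_X+\Delta)$ is Cartier.
\item \cite[Corollary 1.1.2]{BCHM} The log canonical ring of a projective klt $\Q$-pair is finitely generated.
\item \cite[Theorem 1.2]{Fjn} Let $g\colon T\to Z$ be a surjective morphism with connected fibers between normal projective varieties. Let $(T,\Gamma)$ be a sub-klt $\Q$-pair with $g_*\OO_T(\lceil-\Gamma\rceil)=\OO_Z$. Suppose that $K_T+\Gamma\sim_\Q g^*R$ for a $\Q$-Cartier divisor $R$. Then for every ample $\Q$-divisor $S$ on $Z$, there is a klt pair $(Z,\Delta_Z)$ with $K_Z+\Delta_Z\sim_\Q R+S$.
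\end{enumerate}
\end{thm}

The coefficient $n+1$ comes from the next lemma, whose proof is an argument of Fujita \cite{Fjt}.

\begin{lem}\label{nef}
Let $(Z,\Delta_Z)$ be a projective klt pair, and let $\pi\colon Z\to Y$ be a morphism. If $K_Z+\Delta_Z$ is $\pi$-ample, then $K_Z+\Delta_Z+(n+1)\pi^*L$ is nef.
\end{lem}

\begin{proof}
Suppose not. By the cone and contraction theorems \cite[Theorem 3.7]{KM}, this divisor is negative on a $(K_Z+\Delta_Z)$-negative extremal ray, and the ray has a contraction $\varphi$. Let $F$ be a component of largest dimension $d\ge1$ of a nontrivial fiber of $\varphi$. No curve in $F$ is contracted by $\pi$. Thus $d\le n$, and $L_F=\pi^*L|_F$ is ample.

For $1\le j\le n+1$, the divisor $-j\pi^*L-(K_Z+\Delta_Z)$ is $\varphi$-ample. Kawamata--Viehweg vanishing gives $R^d\varphi_*\OO_Z(-j\pi^*L)=0$. The functor $R^d\varphi_*$ is right exact near the point $\varphi(F)$, so $H^d(F,-jL_F)=0$. By duality, $H^0(F,\omega_F\otimes L_F^{\otimes j})=0$.

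Let $\widetilde F\to F$ be a resolution. The direct image of $K_{\widetilde F}$ is a subsheaf of $\omega_F$. Using vanishing on $\widetilde F$, we get
$$
\chi(\widetilde F,K_{\widetilde F}+jL_F)=h^0(\widetilde F,K_{\widetilde F}+jL_F)=0\qquad(1\le j\le n+1).
$$
The left side is a polynomial in $j$ of degree exactly $d\le n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Let $A$ be a very ample multiple of $L$, and put $Q=K_X+\Delta+(n+2)f^*A$. This divisor is $\Q$-linearly equivalent to the log canonical divisor of a klt pair. By Theorem \ref{tools}(1) and (2), there are a multiple $j_0$ of $a$ and a log resolution $\mu\colon T\to X$ such that
$$
|j\mu^*Q|=|jQ_0|+jE\qquad\text{for all positive multiples $j$ of }j_0,
$$
where $|j_0Q_0|$ is free and $E$ is an effective $\Q$-divisor. Below, $j$ always denotes such a multiple. Put $h=f\circ\mu$ and write $K_T+\Gamma=\mu^*(K_X+\Delta)$. We may assume that $\Supp\Gamma\cup\Supp E$ has simple normal crossings. The divisor $\lceil-\Gamma\rceil$ is effective and $\mu$-exceptional.

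By Theorem \ref{tools}(1), the sheaf $\FF_j\otimes A^{\otimes j(n+2)}$ is globally generated. Hence the image of $h^*\FF_j\to\OO_T(j\mu^*(K_X+\Delta))$ is
\begin{equation}\label{image}
\OO_T\bigl(j\mu^*(K_X+\Delta)-jE\bigr).
\end{equation}
Applying Theorem \ref{tools}(1) again, we see that $Q_0-h^*A$ is semiample.

Let $g\colon T\to Z$ be the fibration defined by $Q_0$, so that $Q_0\sim_\Q g^*S$ with $S$ ample. Every curve contracted by $g$ is contracted by $h$. Thus $h=\pi\circ g$ for a morphism $\pi\colon Z\to Y$. The divisor $R=S-(n+2)\pi^*A$ is $\pi$-ample, and
$$
K_T+\Gamma-E\sim_\Q g^*R .
$$

We have $0\le\lceil E-\Gamma\rceil\le jE+\lceil-\Gamma\rceil$. It follows that
$$
H^0(T,jQ_0+\lceil E-\Gamma\rceil)=H^0(T,jQ_0)
$$
for every $j$. Since $S$ is ample, this forces $g_*\OO_T(\lceil E-\Gamma\rceil)=\OO_Z$.

Theorem \ref{tools}(3) therefore applies to $(T,\Gamma-E)$. For each rational $\epsilon>0$, it gives a klt pair with $K_Z+\Delta_Z\sim_\Q R+\epsilon S$. Applying Lemma \ref{nef} and letting $\epsilon\to0$, we find that $R+(n+1)\pi^*L$ is nef. Since $R$ is $\pi$-ample, $R+t\pi^*L$ is ample for $t>n+1$.

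Choose a general effective $\Theta\sim_\Q(a-1)g^*(R+t\pi^*L)$ with small coefficients. Put
$$
\LL=a\mu^*(K_X+\Delta)-\lfloor\Gamma+(a-1)E\rfloor,\qquad B=\{\Gamma+(a-1)E\}+\Theta .
$$
Then $B$ has simple normal crossing support, $\lfloor B\rfloor=0$, and
$$
\LL\sim_\Q K_T+B-(a-1)t\,h^*L .
$$

It remains to check that $h_*\LL=\FF_a$. The inclusion $h_*\LL\subset\FF_a$ holds because $-\lfloor\Gamma+(a-1)E\rfloor\le\lceil-\Gamma\rceil$. Conversely, let $s$ be a local section of $\FF_a$. Applying \eqref{image} to a power of $s$, we see that $\mu^*s$ vanishes along $\lceil aE\rceil$. The coefficients of $\Gamma$ are less than $1$, so $\lceil aE\rceil\ge\lfloor\Gamma+(a-1)E\rfloor$. Hence $s$ is a section of $h_*\LL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that $\FF_a\ne0$. For a line bundle $M$, the sheaf $\FF_a\otimes M$ is a Koll\'ar sheaf of class $M-(a-1)tL$, where $t>n+1$ may be taken arbitrarily close to $n+1$. Theorem \ref{kollar} gives (1), and Theorem \ref{core} gives (3). Since $K_Y+C_nL$ is nef, (2) follows from (3) with $\kappa=\lceil h_n\rceil$ and $M=K_Y+bL$.
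\end{proof}

\section{On the necessity of the canonical twist}

We prove Proposition \ref{example}. It suffices to treat $n=2$: for larger $n$, take the product with $\PP^{n-2}$ and polarize by $L\boxtimes\OO(1)$. The surface $Y$ comes from Miranda's construction of small Seshadri constants \cite[Example 5.2.1]{Laz}.

Fix an integer $e>\max(a,b+1)$, and put $c=e(e-1)$. Let $C\subset\PP^2$ be the closure of the affine curve $y^e=x^{e+1}$. It is rational, its only singular point is the origin $o$, and $\deg\omega_C=c-2$. Its completed local ring at $o$ is $\C[[\tau^e,\tau^{e+1}]]$, with conductor $\tau^c\C[[\tau]]$.

Consider the pencil spanned by $C$ and a general curve of degree $e+1$. All its members are integral, because the non-integral curves of this degree have codimension at least two. Blowing up the base points gives a smooth surface $Y$ and a fibration $Y\to\PP^1$, with fiber $C$ over $0$. Let $E_1$ be one of the exceptional curves. By Nakai's criterion, $L=E_1+2C$ is ample, and $L\cdot C=1$.

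Put $N=ae(e+1)$. Let $Z\to Y$ be the finite cover obtained by the base change $t\mapsto t^N$. Then $Z$ is a normal Gorenstein surface. Its fiber $\{t=0\}$ is again $C$, and $\omega_Z|_C\cong\omega_C$. Let $\pi\colon X\to Z$ be a resolution on which the strict transform $\widetilde C$ is smooth, and let $f\colon X\to Y$ be the composite.

Write $\pi_*(K_X^{\otimes k})=\mathcal I_k\otimes\omega_Z^{\otimes k}$, and put $I=\mathcal I_a\OO_C$. Then
$$
\mathcal Q=I\otimes\omega_C^{\otimes a}\otimes L^{\otimes b}
$$
is a quotient of $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$. We claim that the completion $\widehat I$ at $o$ satisfies
\begin{equation}\label{sandwich}
\tau^{ac}\C[[\tau]]\subset\widehat I\subset\tau^{a(c-1)}\C[[\tau]] .
\end{equation}

By Grauert--Riemenschneider vanishing, the map $\pi_*\OO_X(K_X+\widetilde C)\to\pi_*\omega_{\widetilde C}$ is surjective. Multiplication by $t$ embeds $\OO_X(K_X+\widetilde C)$ in $\OO_X(K_X)$ near the fiber. So $\mathcal I_1\OO_C$ contains the conductor. Since $\mathcal I_1^a\subset\mathcal I_a$, the first inclusion follows.

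For the second inclusion, note that $Z$ is analytically the hypersurface $t^N=y^e-x^{e+1}$ near $o$. It is weighted homogeneous, with weights $Ne$, $N(e+1)$ and $e(e+1)$ for $x$, $y$ and $t$. The generator $dx\wedge dy/t^{N-1}$ of $\omega_Z$ has weight
$$
e(e+1)-N(c-1).
$$
A pluricanonical form that is regular on $X$ is regular along the exceptional divisor of the weighted blow-up. So its lowest weight is positive. Hence every $g\in\mathcal I_a$ has weighted order greater than $aN(c-1)-N$. On $C$ the parameter $\tau$ has weight $N$, so $\ord_\tau(g|_C)\ge a(c-1)$. This proves \eqref{sandwich}.

By \eqref{sandwich}, we have $\m_o\widehat I\subset\tau^{a(c-1)+e}\C[[\tau]]$. The monomials $\tau^i$ with $ac\le i<a(c-1)+e$ are therefore independent in $\widehat I/\m_o\widehat I$. So $\mathcal Q$ needs at least $e-a$ generators at $o$.

On the other hand, \eqref{sandwich} embeds $H^0(C,\mathcal Q)$ in the space of sections of a line bundle on $\PP^1$ of degree
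$$
a(c-2)+b-a(c-1)=b-a .
$$
Thus $h^0(C,\mathcal Q)\le\max(b-a+1,0)<e-a$. It follows that $\mathcal Q$ is not globally generated, and so neither is $f_*(K_X^{\otimes a})\otimes L^{\otimes b}$.\qed

\begin{thebibliography}{BCHM10}

\bibitem[AS95]{AS} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[Dem93]{Dem} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993).

\bibitem[Den21]{Deng} Y. Deng, \emph{Applications of the Ohsawa--Takegoshi extension theorem to direct image problems}, Int. Math. Res. Not. (2021).

\bibitem[Dut17]{Dut} Y. Dutta, \emph{On the effective freeness of the direct images of pluricanonical bundles}, arXiv:1701.08830.

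\bibitem[DM19]{DM} Y. Dutta and T. Murayama, \emph{Effective generation and twisted weak positivity of direct images}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Eji22]{Eji} S. Ejiri, \emph{Notes on direct images of pluricanonical bundles}, arXiv:2210.05157.

\bibitem[Fjn99]{Fjn} O. Fujino, \emph{Applications of Kawamata's positivity theorem}, Proc. Japan Acad. Ser. A \textbf{75} (1999).

\bibitem[Fjt87]{Fjt} T. Fujita, \emph{On polarized manifolds whose adjoint bundles are not semipositive}, in Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10}, 1987.

\bibitem[Han26]{Han} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[Hel97]{Hel} S. Helmke, \emph{On Fujita's conjecture}, Duke Math. J. \textbf{88} (1997).

\bibitem[Iwa20]{Iwai} M. Iwai, \emph{On the global generation of direct images of pluri-adjoint line bundles}, Math. Z. \textbf{294} (2020).

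\bibitem[JM08]{JM} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[Kaw97]{Kaw97} Y. Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. \textbf{308} (1997).

\bibitem[Kaw02]{Kaw02} Y. Kawamata, \emph{On a relative version of Fujita's freeness conjecture}, in Complex Geometry, Springer, 2002.

\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton Univ. Press, 1995.

\bibitem[Kol97]{Kol97} J. Koll\'ar, \emph{Singularities of pairs}, in Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, 1997.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

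\bibitem[Mus02]{Mus} M. Musta\c t\u a, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem[OAI26]{OAI} OpenAI, \emph{Fujita's freeness conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PS14]{PS14} M. Popa and C. Schnell, \emph{On direct images of pluricanonical bundles}, Algebra Number Theory \textbf{8} (2014).

\end{thebibliography}

\end{document}
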